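\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\F}{\mathbb{F}_2}
\newcommand{\R}{\mathbb{R}}
\newcommand{\BB}{\mathfrak{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Ch}{\mathsf{Ch}}
\newcommand{\Cat}{\mathsf{Cat}_\infty}
\newcommand{\Inj}{\mathsf{Inj}}
\newcommand{\PrL}{\mathsf{Pr}_\Lambda}
\newcommand{\Symp}{\mathsf{Symp}}
\newcommand{\Bord}{\mathsf{Bord}_2^{\mathrm{or}}}
\newcommand{\Fuk}{\mathrm{Fuk}}
\newcommand{\CF}{\mathrm{CF}}
\newcommand{\Mod}{\mathrm{Mod}}
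\newcommand{\Alg}{\mathrm{Alg}}
\newcommand{\PSh}{\mathrm{PSh}}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\vdim}{\operatorname{vdim}}

\begin{document}

\title[The monotone A-model is fully extended]{Higher algebra of foams in Floer theory: the monotone A-model is a fully extended field theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper proves that the Floer theory of closed, simply connected, monotone symplectic manifolds is a fully extended oriented two-dimensional topological field theory, with Lagrangian correspondences as defects. The domains are foams: surfaces of arbitrary topology attached along seams, each seam being labeled by a Lagrangian submanifold of a product. By counting pseudo-holomorphic maps over cubes of metric trees, we construct a symmetric monoidal $\infty$-functor from the bordism $\infty$-category of foams to chain complexes. We deduce a symmetric monoidal $(\infty,2)$-category of symplectic manifolds in which the tensor product is the cartesian product, the morphism categories contain the Fukaya categories, and every object is fully dualizable. Each manifold is the value on the point of an oriented extended field theory whose value on the circle is its Floer complex. The proof assumes no generation property of the Fukaya category and does not use the cobordism hypothesis. Complexes are ungraded and have coefficients in $\F$.
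\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\part*{Introduction}

\paragraph{\textit{\textbf{Background}}}
Morse and Floer theory produce operations by counting solutions of an equation on a varying domain. Mazuir \cite{Maz} studies the higher homotopies between such operations in Morse theory. Counts over the cubes of metric trees give $\Omega BAs$-structures, a simplex of perturbation data gives a higher morphism, and data prescribed on part of a simplex can be filled. He also isolates the difficulty that arises next. Two families over the same simplex have to be composed along a diagonal, and the Alexander--Whitney diagonal is not compatible with tensor products.

The intended field of application of this algebra is symplectic topology. There one counts maps from surfaces with cylindrical ends \cite{PSS}, from disks with Lagrangian boundary conditions \cite{Sei}, and from quilts whose seams lie on Lagrangian correspondences \cite{WW2}. In cohomology these counts define a two-dimensional field theory and the Wehrheim--Woodward $2$-category \cite{WW1}. At the chain level, Costello \cite{Cos} and Lurie \cite{Lur} explain how a Calabi--Yau category generates a field theory, the model example being the Fukaya category. This route gives a theory defined on all surfaces only when the Fukaya category is homologically smooth, which is not known in general. Even then, its operations are defined algebraically and remain to be compared with counts of curves.

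\paragraph{\textit{\textbf{Motivational question}}}
Do the counts on surfaces of all topological types, with boundaries and seams, fit into one homotopy coherent functor that is compatible with products and local down to points? In other words, is the A-model a fully extended topological field theory? We show that it is, in the monotone case.

\paragraph{\textit{\textbf{Outline of the paper and main results}}}
Fix $\tau>0$. A \emph{target} is a closed, connected, simply connected symplectic manifold with $[\omega]=2\tau c_1$, for instance a Fano manifold. A \emph{brane} is a closed, connected, orientable monotone Lagrangian submanifold whose count of Maslov index $2$ disks is even. We write $\cD$ for the $\infty$-category of ungraded complexes over $\F$.

In part~\ref{p:top} we define a symmetric monoidal $(\infty,2)$-category $\BB$. Its objects are finite signed sets labeled by targets, its $1$-morphisms are graphs whose vertices are labeled by branes in products, and its $2$-morphisms are foams. For each target it contains a copy of the oriented bordism category $\Bord$. The endomorphisms of the empty set form the $\infty$-category $\cF$ of closed graphs and foams, whose mapping spaces are the moduli spaces $\coprod_\Sigma B\Diff_\partial(\Sigma)$. In part~\ref{p:alg} we reduce the construction of symmetric monoidal functors on $\cF$ to a family of equations indexed by trees. In part~\ref{p:geo} we solve these equations in Floer theory.

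\begin{maintheorem}\label{th:A}
There is a symmetric monoidal $\infty$-functor $\CF:\cF\to\cD$ which sends a closed graph to its Floer complex, and a foam to the homotopy class of the map counting pseudo-holomorphic maps from that foam. Up to equivalence, it does not depend on the choices made in its construction.
\end{maintheorem}

There is no restriction on the genus or on the number of incoming and outgoing ends, and closed surfaces are allowed. For two graphs $a,b$ with the same boundary, let $\bar a$ be $a$ with its orientation reversed and let $\bar a\cup b$ be the closed graph obtained by gluing.

\begin{maintheorem}\label{th:B}
There is a symmetric monoidal $(\infty,2)$-category $\Symp$, enriched in presentable $\cD$-linear $\infty$-categories, and a symmetric monoidal functor $\BB\to\Symp$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item Every object is equivalent to a target. The unit is the point, $M\otimes N\simeq M\times N$, and the dual of $M$ is $M^-=(M,-\omega)$. Every object is fully dualizable.
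\item We have $\Symp(\pt,\pt)\simeq\cD$, and the induced functor $\cF\to\cD$ is $\CF$.
\item The category $\Symp(M,N)$ is compactly generated by the graphs from $M$ to $N$. The complex of morphisms from $a$ to $b$ is $\CF(\bar a\cup b)$, and $\bar a$ is both left and right adjoint to $a$.
\item The branes of $M^-\times N$ span a full subcategory of $\Symp(M,N)$ which is equivalent to their Fukaya $A_\infty$-category $\Fuk(M^-\times N)$.
\end{enumerate}
\end{maintheorem}

\begin{maintheorem}\label{th:C}
For every target $M$ there is a symmetric monoidal functor of $(\infty,2)$-categories
\[ Z_M:\Bord\longrightarrow\Symp \]
which sends the positive point to $M$ and the circle to the Hamiltonian Floer complex of $M$. In cohomology the pair of pants acts by the quantum product. A closed surface is sent to the Gromov--Witten count, modulo $2$, of maps from that surface with a fixed complex structure.
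\end{maintheorem}

When $M$ has enough Lagrangians, the theory takes its values in the usual $(\infty,2)$-category $\PrL$ of presentable $\cD$-linear $\infty$-categories.

\begin{maintheorem}\label{th:D}
Suppose that the diagonal is split-generated by products of branes in $\Fuk(M^-\times M)$. Then there is a symmetric monoidal functor $\Bord\to\PrL$ which sends the point to the derived category of modules over $\Fuk(M)$, and whose restriction to closed $1$-manifolds and the surfaces between them is $\CF$. In particular the Hochschild complex of $\Fuk(M)$ is equivalent to the Floer complex of $M$, compatibly with the operations of all families of surfaces in this theory.
\end{maintheorem}

Two obstacles stand in the way of a direct construction of $\CF$. Families over a common base are glued by a fiber product, which is the difficulty met in \cite{Maz}. Moreover, foams have symmetries, so that transversality cannot be achieved equivariantly. We avoid both by replacing $\cF$ with an operad \emph{in sets}, with free actions of the symmetric groups, from which the functor is recovered by localization. Its operations are families of topological foams over simplices. The perturbation data never depend on the simplex parameter, which only enters through a topological marking.

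\paragraph{\textit{\textbf{Relation to earlier work}}}
Ma'u, Wehrheim and Woodward \cite{MWW} construct $A_\infty$-functors from monotone correspondences and a first homotopy for their composition. Fukaya \cite{Fuk} treats all closed symplectic manifolds and proves associativity up to homotopy. The program of Bottman and his collaborators \cite{AB,BW} aims at a coherent $2$-categorical structure by means of colliding seams, which we do not use. A monoidal $2$-category of symplectic manifolds with duals is anticipated by Pascaleff \cite{Pas}. For a single manifold, Abouzaid, Groman and Varolgunes \cite{AGV} construct the genus zero operations at the chain level, and Hirschi and Hugtenburg \cite{HH} construct open--closed theories over compactified moduli spaces. The hypothesis of Theorem~\ref{th:D} goes back to \cite{AS}.

The analysis we use is that of \cite{Sei,WW2,Mau,MWW}, with non-split perturbations in the spirit of \cite{LL}. Foams appear as domains for the B-model in \cite{KR}. The cubes of metric trees and the rectification of section~\ref{s:trees} are those of Boardman and Vogt \cite{BV}, and Proposition~\ref{pr:filling} is modeled on the filling theorem of \cite{Maz}. Section~\ref{s:operad} uses a Grothendieck construction in the manner of Thomason \cite{Tho}. Section~\ref{s:lin} is related to the unfolding of higher categories in \cite[\S3.3]{Lur}. The limits of our results are listed in section~\ref{s:towards}.

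\part{The bordism category of foams}\label{p:top}

\section{Foams}

\subsection{Conventions}
A \emph{complex} is an $\F$-vector space with an endomorphism of square zero. Equivalently, it is a dg-module over the graded field $\Lambda=\F[u^{\pm1}]$, where $|u|=1$. Complexes form a symmetric monoidal category $\Ch$, and its localization $\Ch\to\cD$ at the quasi-isomorphisms is symmetric monoidal. We write $\PrL$ for the $\cD$-modules in presentable $\infty$-categories. All manifolds and sets are taken in a fixed universe.

A symmetric monoidal $(\infty,2)$-category \emph{has duals} if its objects are dualizable and its $1$-morphisms have left and right adjoints. The image of any of its objects under a symmetric monoidal functor is then fully dualizable.

\subsection{Targets and branes}
Targets are stable under products and under $M\mapsto M^-$, and the point is a target.

\begin{definition}
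A \emph{brane} in a target $M$ is a closed, connected, orientable Lagrangian submanifold $L$ such that $\omega=\tau\mu$ on $\pi_2(M,L)$ and $w(L)=0$. Here $\mu$ is the Maslov index, and $w(L)\in\F$ is the number of pseudo-holomorphic disks of Maslov index $2$ through a generic point of $L$.
\end{definition}

Maslov indices are even by orientability, and $w(L)$ does not depend on the almost complex structure \cite{Oh}. It vanishes if the minimal Maslov number exceeds $2$. A brane in $M$ is also a brane in $M^-$.

\begin{lemma}\label{l:branes}
Products of branes are branes, and the diagonal $\Delta_M\subset M^-\times M$ is a brane.
\end{lemma}

\begin{proof}
For a split almost complex structure, a disk of Maslov index $2$ on $L\times L'$ has one constant component. Hence $w(L\times L')=w(L)+w(L')$. A disk on $\Delta_M$ is a sphere in $M$, and its Maslov index is twice the Chern number, so $\Delta_M$ is monotone. For generic $J$ the holomorphic spheres of Chern number $1$ sweep out a subset of codimension at least $2$. Computing with $(-J)\oplus J$ gives $w(\Delta_M)=0$.
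\end{proof}

\subsection{Graphs and foams}
A \emph{signed set} is a compact oriented $0$-manifold $A$ whose points $i$ are labeled by targets $M_i$. We put $M_A=\prod_{i\in A}M_i^{\pm}$, the signs being given by the orientation. A target is identified with a positive point. A \emph{junction} is a pair $(A,L)$ of a nonempty signed set and a brane $L\subset M_A$.

\begin{definition}
Let $d\in\{1,2\}$. A \emph{seamed $d$-manifold} consists of
\begin{enumerate}[label=(\roman*)]
\item a compact oriented topological $d$-manifold $S$, whose components are labeled by targets;
\item a compact oriented $(d-1)$-manifold $Y$, whose components $\sigma$ are labeled by junctions $(A_\sigma,L_\sigma)$;
\item an embedding $\coprod_\sigma A_\sigma\times\sigma\to\partial S$ which preserves labels and orientations.
\end{enumerate}
For $d=1$ we speak of a \emph{graph}, and the components of $S$ and $Y$ are its \emph{edges} and \emph{vertices}. For $d=2$ we speak of a \emph{foam}, and they are its \emph{patches} and \emph{seams}.
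\end{definition}

Thus $|A_\sigma|$ sheets meet along the seam $\sigma$. The \emph{boundary} is the closure of the part of $\partial S$ not covered in (iii). The boundary of a graph is a signed set, and the graph is \emph{closed} if this set is empty. The boundary of a foam is a closed graph with vertices $\partial Y$. Homeomorphisms are required to preserve all the structure.

A generalized Lagrangian correspondence in the sense of \cite{WW1} is a linear graph with bivalent vertices. A quilt is a foam whose seams have one or two sheets.

\subsection{The $(\infty,2)$-category $\BB$}
A graph \emph{from $A$ to $B$} has boundary $-A\sqcup B$. It is \emph{trivial} if it is homeomorphic to $A\times[0,1]$. A \emph{square} is a foam whose boundary is cut into four graphs: a source, a target, and two trivial sides joining them. For $m,n\geq1$ an \emph{$(m,n)$-grid} is a foam cut into $m$ columns and $n$ rows of squares. An $(m,0)$-grid is a graph cut into $m$ composable graphs, a $(0,n)$-grid is a trivial graph cut into $n$ trivial graphs, and a $(0,0)$-grid is a signed set.

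Let $G^k_{m,n}\langle r\rangle$ be the groupoid of locally trivial bundles over the simplex $\Delta^k$ whose fibers are $(m,n)$-grids written as a disjoint union of $r$ grids. It is simplicial in $k$. It is semi-simplicial in $m$ and in $n$, a face map forgetting an inner cut or discarding an outer row or column. It is also a functor of the pointed set $\langle r\rangle$, by merging and discarding summands. We write $G_{m,n}\langle r\rangle$ for the geometric realization in $k$.

Identities are supplied by a theorem of Haugseng \cite{Hau}, which extends one of Harpaz \cite{Har}. A \emph{quasi-unit} of a semi-simplicial Segal object $X$ is a map $X_0\to X_1$ over $X_0\times X_0$ such that composition with it, on either side, is homotopic to the identity of $X_1$ over $X_0\times X_0$. The theorem states that, in any $\infty$-category with finite limits, forgetting the degeneracies is an equivalence from Segal objects to the $\infty$-category of semi-simplicial Segal objects admitting quasi-units and maps preserving them.

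\begin{proposition}\label{pr:bord}
The spaces $G_{m,n}\langle r\rangle$ define a symmetric monoidal $(\infty,2)$-category $\BB$ with duals. The graph $\bar a$ is left and right adjoint to $a$.
\end{proposition}

\begin{proof}
For fixed $k$ the Segal maps in $m$, $n$ and $r$ are equivalences of groupoids, since a grid is obtained by gluing its pieces. Every bundle over $\Delta^k$ is trivial, so $\pi_0G^k_{m,n}\langle r\rangle$ does not depend on $k$. Realization therefore commutes with the fiber products in the Segal conditions \cite[Lemma 5.5.6.17]{HA}, and $G_{m,n}\langle1\rangle$ is the disjoint union of the classifying spaces of the homeomorphism groups of the grids. The homeomorphisms of an interval fixing its endpoints form a contractible group, so $G_{0,\bullet}$ is constant.

Taking the product with $[0,1]$ gives a quasi-unit in each direction. Indeed, the collars of a face of a grid that are compatible with its cuts and seams form a contractible space, and a collar identifies the grid with its extension by a product. Applying the theorem above once in each direction and then completing, we obtain $\BB$.

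Duals can be checked in the homotopy bicategory. The graph $A\times[0,1]$ exhibits $-A$ as the dual of $A$. For $a:A\to B$, the boundary of the foam $a\times[0,1]$ is the union of $a$, $\bar a$, $A\times[0,1]$ and $B\times[0,1]$. Cutting $A\times[0,1]$ into a source and two sides makes this foam a square $\id_A\Rightarrow\bar a\circ a$. Cutting $B\times[0,1]$ instead gives a square $a\circ\bar a\Rightarrow\id_B$. Each zigzag composite consists of two copies of $a\times[0,1]$ glued end to end, together with collars. It is thus homeomorphic to a product relative to its boundary. Hence $a\dashv\bar a$, and the same argument gives $\bar a\dashv a$.
\end{proof}

We set $\cF=\BB(\emptyset,\emptyset)$. The incoming and outgoing graphs of a foam $\Sigma$ in $\cF$ are its \emph{ends}, and a subscript $\partial$ refers to automorphisms fixing them.

\begin{lemma}\label{l:smooth}
A foam $\Sigma$ with smooth ends has a smooth structure extending that of its ends, which is unique up to diffeomorphism relative to the ends. The map $\Diff_\partial(\Sigma)\to\Homeo_\partial(\Sigma)$ is a weak equivalence.
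\end{lemma}

\begin{proof}
For compact manifolds of dimension at most $2$, relative to the whole boundary, this is classical \cite{EE,ES,Ham}. For a foam, smooth $Y$ first and then $S$. Both groups fiber over the corresponding groups of $Y$ relative to $\partial Y$, with the same image on $\pi_0$. The fibers are the groups of $S$ relative to $\partial S$. We conclude by comparing the two fibrations.
\end{proof}

For the same reason, the grids with no seams and with a single label form a model for the category $\Bord$ of \cite{Lur,CS}. Each target $M$ thus gives a symmetric monoidal functor $\Bord\to\BB$.

\section{Linearization}\label{s:lin}

In a category with duals, a functor on the endomorphisms of the unit determines a linear version of the whole category. We use three facts on enriched $\infty$-categories \cite{GH,Hei,Hin2}.
\begin{enumerate}[label=(E\arabic*)]
\item Lax symmetric monoidal functors, and monoidal transformations between them, transport symmetric monoidal enriched categories by acting on morphism objects.
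\item Let $\cW$ be presentably symmetric monoidal. A commutative $\cW$-algebra in presentable $\infty$-categories is a symmetric monoidal $\cW$-enriched category. Every small symmetric monoidal $\cW$-enriched category embeds monoidally into such an algebra, namely its enriched presheaves with Day convolution.
\item A module category admitting internal morphism objects is enriched by them, naturally with respect to equivariant functors.
\end{enumerate}

\begin{proposition}\label{pr:lin}
Let $\mathcal B$ be a small symmetric monoidal $(\infty,2)$-category with duals, let $E=\mathcal B(1,1)$, and let $Z:E\to\cD$ be symmetric monoidal. There is a symmetric monoidal $\PrL$-enriched category $\mathcal B_Z$ with the same objects, and a symmetric monoidal functor $\mathcal B\to\mathcal B_Z$, such that:
\begin{enumerate}[label=(\roman*)]
\item $\mathcal B_Z(1,1)\simeq\cD$, and the induced functor $E\to\cD$ is $Z$;
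\item the category $\mathcal B(x,y)\simeq\mathcal B(1,x^\vee\otimes y)$ is enriched in $E$ by $[a,b]=a^R\circ b$, where $a^R$ is the right adjoint of $a:1\to x^\vee\otimes y$;
\item the objects of $\mathcal B(x,y)$ compactly generate $\mathcal B_Z(x,y)$, and the full subcategory they span is obtained by applying $Z$ to the enrichment in (ii).
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\mathcal P$ be the category of $\Cat$-enriched presheaves on $\mathcal B$. The structure functor $i:\Cat\to\mathcal P$ is symmetric monoidal, and its right adjoint sends the unit to $E$. The counit $i(E)\to1$ is therefore a map of commutative algebras. Extension of scalars along it gives a symmetric monoidal left adjoint $\Mod_E(\Cat)\to\mathcal P$ extending $i$. By (E2), the enrichment of $\mathcal P$ lifts to $\Mod_E(\Cat)$ as a symmetric monoidal enrichment, and so does that of its full subcategory $\mathcal B$.

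Write $\PSh$ for presheaves of spaces. We define $\mathcal B_Z$ by transport along the symmetric monoidal functor
\[ \mathbb L:\Mod_E(\Cat)\longrightarrow\PrL,\qquad \mathbb L(N)=\PSh(N)\otimes_{\PSh(E)}\cD . \]
The monoidal transformation $N\to\mathbb L(N)$ gives the functor $\mathcal B\to\mathcal B_Z$. For $N=E$ this transformation is $Z$, which proves (i).

For the other points we may assume that $x=1$, and we put $N=\mathcal B(1,y)$. The $E$-linear functor $E\to N$, $e\mapsto a\circ e$, has the right adjoint $b\mapsto a^R\circ b$. This proves (ii). The objects of $E$ are dualizable because the $1$-morphisms of $\mathcal B$ have adjoints, so this right adjoint is also $E$-linear. The functor $\mathbb L$ is compatible with the action of $\Cat$ and hence preserves $E$-linear adjunctions. It follows that $\hom(a,-):\mathbb L(N)\to\cD$ preserves colimits and sends $b$ to $Z(a^R\circ b)$. Thus $a$ is compact, and the enriched functor given by (E3) is fully faithful. The objects of $N$ generate $\mathbb L(N)$ by construction.
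\end{proof}

For $\mathcal B=\BB$, the proof of Proposition~\ref{pr:bord} makes this enrichment explicit up to homotopy. We have $[a,b]=\bar a\cup b$, and the identity of $a$ is the foam $a\times[0,1]$. The \emph{composition foam} $[a,b]\sqcup[b,c]\to[a,c]$ is the union of $a\times[0,1]$, $b\times[0,1]$, $c\times[0,1]$ and of one hexagon for each point of the common boundary of $a$, $b$ and $c$.

\part{From trees to symmetric monoidal functors}\label{p:alg}

\section{Tree algebras}\label{s:trees}

Let $P$ be a colored operad in sets on which the symmetric groups act freely. We index the inputs of an operation by an arbitrary finite set, so that freeness means that operations have no automorphisms.

A \emph{tree} with output color $c$ is, recursively, an operation with output $c$ (the root) together with trees of matching colors attached to some of its inputs. The attachments are the \emph{edges} of the tree, and the inputs to which nothing is attached are its \emph{inputs}. Identities and nullary operations are allowed as vertices. Trees have no automorphisms. An edge $e$ of $T$ can be contracted by composing in $P$, which gives a tree $T/e$. It can also be cut, which gives a lower tree $T'_e$ containing the root and an upper tree $T''_e$.

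\begin{definition}
A \emph{tree algebra} over $P$ consists of complexes $C(c)$ and, for every tree $T$ with inputs $c_i$ and output $c$, of a linear map $\mu_T:\bigotimes_iC(c_i)\to C(c)$ such that
\begin{equation}\label{eq:master}
[\partial,\mu_T]=\sum_e\mu_{T/e}+\sum_e\mu_{T'_e}\circ_e\mu_{T''_e}.
\end{equation}
We also require that $\mu_{1_c}$ be homotopic to the identity, where $1_c$ is the identity operation seen as a tree with one vertex.
\end{definition}

For the associative operad and trees whose vertices have arity at least $2$, these are the $\Omega BAs$-equations used in \cite{Maz}. A map of operads $f:P'\to P$ pulls back tree algebras by $\mu_T=\mu_{f(T)}$.

\begin{proposition}\label{pr:rect}
A tree algebra $C$ determines a $P$-algebra $R=R(C)$ in $\Ch$, with homotopy equivalences $R(c)\to C(c)$ under which an operation $p$ acts in cohomology by $\mu_p$. For a map $f:P'\to P$ of operads with free actions, there is a quasi-isomorphism of $P'$-algebras $R(f^*C)\to f^*R(C)$.
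\end{proposition}

\begin{proof}
Let $R(c)=\bigoplus_T\bigotimes_iC(c_i)$, the sum being over the trees with output $c$, and put
\[ d(T;x)=(T;\partial x)+\sum_e(T/e;x)+\sum_e(T'_e;\mu_{T''_e}x). \]
Consider the terms of $d^2$ in which an edge $e$ is cut and the other step takes place inside $T''_e$, at one of its inputs or at its output. For fixed $e$ they add up to zero by \eqref{eq:master}. In all the other terms the two steps commute, so these terms cancel in pairs. Hence $d^2=0$.

An operation $p$ acts on elements $(T_j;x_j)$ by composing $p$ with the roots of the $T_j$, without creating any edge. This action commutes with $d$, and it is strictly associative, equivariant and unital.

Define $\pi(T;x)=\mu_Tx$ and $\iota(x)=(1_c;x)$. The map $\pi$ is a chain map by \eqref{eq:master}, and $\pi\iota=\mu_{1_c}$. Let $T^+$ be the tree obtained by attaching $T$ to a new root $1_c$, and put $h(T;x)=(T^+;x)$. Contracting and cutting the new edge gives $dh+hd=\id+\iota\pi$. Thus $\pi$ and $\iota$ are inverse homotopy equivalences, and $\pi\big(p(\iota x_1,\dots,\iota x_n)\big)=\mu_p(x_1,\dots,x_n)$. Finally, $(T;x)\mapsto(f(T);x)$ is a map of $P'$-algebras commuting with $\pi$.
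\end{proof}

\section{A discrete operad of foams}\label{s:operad}

\subsection{Definition}
Call a cospan $\Gamma\to\Sigma\leftarrow\Gamma'$ of closed graphs \emph{thin} if both maps are homeomorphisms. Let $\cF^k_+$ be the following symmetric monoidal $(2,1)$-category. Its objects are the closed graphs. A morphism is a cospan $\Gamma\times\Delta^k\to\Sigma\leftarrow\Gamma'\times\Delta^k$ of bundles over $\Delta^k$, whose fibers are disjoint unions of a foam and of a thin cospan. The $2$-morphisms are the isomorphisms of cospans. Composition is by gluing, and the tensor product is the disjoint union.

Let $|\Sigma|$ be the set of points of the total space of $\Sigma$ which do not lie on the incoming end. It is empty for a thin cospan, and it turns both composition and disjoint union into disjoint union of sets. Let $\Inj$ be the category of sets of cardinality at most that of $\R$, with injections as morphisms.

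\begin{definition}
The operad $P$ has as colors the triples $(k,\Gamma,U)$ with $k\geq0$, $\Gamma$ a closed graph and $U\in\Inj$, such that $\Gamma$ and $U$ are not both empty. An operation from $(k_i,\Gamma_i,U_i)_{i\in I}$ to $(k,\Gamma,U)$ is an isomorphism class of the following data:
\begin{enumerate}[label=(\roman*)]
\item increasing injections $\theta_i:[k]\to[k_i]$;
\item a morphism $\Sigma:\coprod_i\Gamma_i\to\Gamma$ of $\cF^k_+$;
\item an injection $j:|\Sigma|\sqcup\coprod_iU_i\to U$.
\end{enumerate}
To compose at the input $i$, we restrict the inserted cospan to the face $\theta_i:\Delta^k\to\Delta^{k_i}$, glue it to $\Sigma$, and compose the injections.
\end{definition}

An automorphism of these data, even one allowed to permute the inputs, fixes $|\Sigma|$ and the $U_i$ because of $j$. It fixes the thin part of $\Sigma$, which is identified with a part of the outgoing end. It is therefore the identity. Consequently the representative of an operation is unique up to a unique isomorphism, and the symmetric groups act freely on $P$.

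\subsection{Algebras over $P$ give functors on $\cF$}

\begin{proposition}\label{pr:descent}
Let $R$ be a $P$-algebra in $\Ch$. Suppose that every operation whose cospan is thin or is a product cylinder acts by a quasi-isomorphism. Then $R$ determines a symmetric monoidal functor $\cF\to\cD$. It sends $\Gamma$ to $R(0,\Gamma,U)$, and a foam to the action of any operation with $k=0$ lying over it. Quasi-isomorphic algebras give equivalent functors.
\end{proposition}

\begin{proof}
We first add the colors $(k,\emptyset,\emptyset)$ to $P$ and give them the value $\F$. An operation with such an output has only such inputs and an empty cospan, and we let it act by multiplication. Any other operation acts after deleting these inputs. This extends $R$ to the enlarged operad.

\emph{Step 1.} Let $\cO_k$ be the $\infty$-operad underlying $\cF^k_+$, and let $P_k\subset P$ be the full suboperad on the colors with first entry $k$. Letting $\Sigma$ act by $(U_i)\mapsto|\Sigma|\sqcup\coprod_iU_i$ defines an $\cO_k$-monoidal category whose value on every graph is $\Inj$. The operations of its Grothendieck construction are the pairs $(\Sigma,j)$. As these have no automorphisms, the Grothendieck construction is $P_k$.

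Hence $P_k^\otimes\to\cO_k^\otimes$ is a cocartesian fibration. Its fibers are powers of $\Inj$, which have an initial object and are thus weakly contractible. Such a fibration is the localization at the morphisms lying in the fibers \cite[Proposition 2.1.4]{Hin1}. Since inert morphisms lift to inert morphisms, the functor
\begin{equation}\label{eq:ff}
\Alg_{\cO_k}(\cD)\longrightarrow\Alg_{P_k}(\cD)
\end{equation}
is fully faithful, and its image consists of the algebras on which the injections $U\to U'$ act by equivalences.

\emph{Step 2.} An injection $\theta:[k']\to[k]$ induces restriction maps $P_k\to P_{k'}$ and $\cO_k\to\cO_{k'}$, compatible with Step 1. Let $R_k$ be the restriction of $R$ to $P_k$. The unary operations $(\theta,\id,\id)$ define a map of $P_k$-algebras from $R_k$ to the pullback of $R_{k'}$. These maps are strictly functorial in $\theta$, and they are quasi-isomorphisms by hypothesis. A limit of $\infty$-categories is the category of cartesian sections of the associated fibration \cite[Corollary 3.3.3.2]{HTT}, so $R$ defines an object of $\lim_k\Alg_{P_k}(\cD)$. By Step 1 this object lies in $\lim_k\Alg_{\cO_k}(\cD)$.

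We thus have a compatible family of lax symmetric monoidal functors $\cF^k_+\to\cD$. Their monoidal structure maps, including the unit, are the actions of thin operations. These functors are therefore symmetric monoidal.

\emph{Step 3.} A bundle of $(1,n)$-grids with empty sides over $\Delta^k$ is a chain of $n$ composable morphisms of $\cF^k_+$. Step 2 hence maps the part of $G^k_{1,n}\langle r\rangle$ with empty sides to the Rezk nerve of $\cD^{r}$, naturally in $n$, in $r$ and in the face maps in $k$. Geometric realization can be computed with the face maps alone. We obtain a symmetric monoidal map of semi-simplicial Segal spaces from $\cF$ to $\cD$. It sends the quasi-unit $\Gamma\mapsto\Gamma\times[0,1]$ to a family of equivalences $\epsilon$ with $\epsilon\circ\epsilon\simeq\epsilon$, so that $\epsilon\simeq\id$. By \cite{Hau} it lifts uniquely to a symmetric monoidal functor. Each step is functorial in $R$.
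\end{proof}

\part{Foams in Floer theory}\label{p:geo}

\section{The Floer functor}

We now construct a tree algebra over $P$. The proofs of Lemma~\ref{l:coh} and of Propositions~\ref{pr:filling} and~\ref{pr:master} are postponed to section~\ref{s:analysis}.

\subsection{The Floer complex of a closed graph}
A \emph{folding} of a closed graph $\Gamma$ is a subdivision of its edges into segments, together with a continuous function $t:S\to[0,1]$. We require that $t$ map each segment homeomorphically onto $[0,1]$ and take a single value on the points forming each vertex. Foldings exist: put $t=0$ at the vertices, and subdivide each interval once and each circle twice. A folding gives $\Gamma$ a metric in which the segments have length $1$.

Orient the cylinder $\R\times\Gamma$ as a bordism from $s=+\infty$ to $s=-\infty$. Let $M_\Gamma$ be the product of the labels of the segments, where a factor $M$ is replaced by $M^-$ if $(s,t)$ are negatively oriented coordinates on the corresponding strip. For $\nu\in\{0,1\}$, let $\mathbf L_\nu\subset M_\Gamma$ be the product of the branes at the vertices with $t=\nu$ and of the diagonals at the subdivision points with $t=\nu$. These are branes by Lemma~\ref{l:branes}. A map on $\R\times\Gamma$ which sends each seam to its brane is the same thing as a strip in $M_\Gamma$ with boundary on $\mathbf L_0$ and $\mathbf L_1$.

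\begin{definition}
An \emph{end datum} for $\Gamma$ is a folding together with a Floer datum $(H_t,J_t)$ for the pair $(\mathbf L_0,\mathbf L_1)$, such that the chords are nondegenerate, the trajectories are regular and the Floer differential has square zero. The resulting Floer complex is denoted $C(\Gamma)$.
\end{definition}

A generic Floer datum has these properties, since Oh's theorem \cite{Oh} gives $\partial^2=(w(\mathbf L_0)+w(\mathbf L_1))\,\id=0$. We have $C(\emptyset)=\F$. We do not require $H_t$ and $J_t$ to respect the product decomposition of $M_\Gamma$. This avoids the problem of trajectories with constant components \cite{WW3}, at the price of the zones in the next definition.

\subsection{Decorated foams}
A \emph{sheetwise} perturbation datum on a smooth foam consists, on each patch labeled by $M$, of a family $J$ of compatible almost complex structures on $M$ and of a $1$-form $K$ with values in $C^\infty(M)$, vanishing on the vectors tangent to the seams.

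\begin{definition}
Let $X$ be a smooth foam with incoming ends $\Gamma_i$ and outgoing end $\Gamma$, all equipped with end data. A \emph{decoration} of $X$ consists of:
\begin{enumerate}[label=(\roman*)]
\item a Riemannian metric which is the product of an interval and of the given metric near each end, and which near each seam with several sheets is a product inducing the same metric on the seam from every sheet;
\item finitely many disjoint \emph{zones}, covering a neighborhood of the ends, each isometric to the product $I\times\Gamma'$ of an interval and of a folded closed graph;
\item a sheetwise perturbation datum outside the zones, and in each zone a perturbation datum in the sense of \cite[\S8]{Sei} on the strip $I\times[0,1]$, with target $M_{\Gamma'}$ and boundary conditions $\mathbf L_0,\mathbf L_1$.
\end{enumerate}
Where a zone meets the rest of the foam, its datum must be induced by the sheetwise datum. Near an end, the folding and the datum $(H_t\,dt,J_t)$ must be those of the end. Zones in which the datum is sheetwise may be added or removed at will. In a smooth family of decorated foams, the zones are only required to exist locally on the base.
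\end{definition}

Attach half-infinite cylinders to the ends. A \emph{solution} is a map $u$ sending each patch to its label, such that $(u(i,z))_{i\in A_\sigma}\in L_\sigma$ for each point $z$ of a seam $\sigma$, which converges to chords at the ends and satisfies
\[ (du-X_K)^{0,1}=0. \]
In a zone this equation is imposed on the folded strip. For a family over a manifold $Q$, a solution is a pair $(q,u)$ and its \emph{virtual dimension} is $\vdim u=\ind u+\dim Q$. The family is \emph{regular} if the linearized operator, including the directions of $Q$, is onto at every solution of virtual dimension at most $1$. The \emph{count} of a regular family is the map $\bigotimes_iC(\Gamma_i)\to C(\Gamma)$ given by its solutions of virtual dimension $0$, provided that they are finite in number.

\begin{lemma}\label{l:coh}
The count of a regular decorated foam is a chain map. For given end data, the induced map in cohomology depends only on the foam up to homeomorphism relative to its ends, and it is compatible with gluing. It is the identity for a product cylinder with the same datum at both ends. It is an isomorphism for every cylinder, whatever the end data and however the incoming graph is divided into ends.
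\end{lemma}

\subsection{Systems of decorations}
Choose an end datum for every closed graph. Let $T$ be a tree of $P$ with set of edges $E(T)$ and output color $(k,\Gamma,U)$, and put $Q_T=[0,\infty)^{E(T)}$. Restrict the cospans at all the vertices to $\Delta^k$, along the composites of the maps $\theta_i$. For $\ell\in Q_T$, glue them by inserting at each edge $e$ a cylinder on its graph $\Gamma_e$ of length $\max(\ell_e-1,0)$. Finally, attach a collar $[0,1]\times\Gamma$ to the outgoing end. This defines a family
\[ \Sigma_T\longrightarrow Q_T\times\Delta^k . \]
Its fibers have no thin part, thanks to the last collar. It is locally trivial relative to the ends, since a short cylinder can be absorbed in a collar on its outgoing side.

\begin{definition}
A \emph{system} assigns to each tree $T$ a smooth family $X_T\to Q_T$ of decorated foams and a \emph{marking}, that is, an isomorphism $\phi_T:X_T\times\Delta^k\to\Sigma_T$ of topological bundles relative to the ends. For some constants $0<\varepsilon_T<1$ and $R_T>2$, and for every edge $e$, we require:
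\begin{itemize}
\item[(S0)] where $\ell_e<\varepsilon_T$, the pair $(X_T,\phi_T)$ is pulled back from $(X_{T/e},\phi_{T/e})$;
\item[(S$\infty$)] where $\ell_e>R_T$, it is obtained by gluing the pairs of $T'_e$ and $T''_e$ along the cylinder $[0,\ell_e-2]\times\Gamma_e$, equipped with its end datum.
\end{itemize}
The system is \emph{regular} if all the families $X_T$ are regular.
\end{definition}

Marked families have no automorphisms, so these conditions involve no further choice. Note that $X_T$ is a family over $Q_T$ alone. A set of trees is \emph{closed} if it is stable under contracting and cutting edges.

\begin{proposition}\label{pr:filling}
Every regular system defined on a closed set of trees extends to a regular system on all trees.
\end{proposition}

\begin{proposition}\label{pr:master}
For a regular system, the counts $\mu_T$ of the families $X_T$ are finite and satisfy \eqref{eq:master}.
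\end{proposition}

\subsection{Proof of Theorem~\ref{th:A}}
Choose a regular system and put $C(k,\Gamma,U)=C(\Gamma)$. By Proposition~\ref{pr:master} and Lemma~\ref{l:coh} this is a tree algebra. If the cospan of an operation $p$ is thin or is a product cylinder, then $X_p$ is a cylinder and $\mu_p$ is a quasi-isomorphism. The algebra $R(C)$ of Proposition~\ref{pr:rect} therefore satisfies the hypothesis of Proposition~\ref{pr:descent}. We let $\CF$ be the resulting functor. It has the stated values on graphs and foams.

Consider now two choices of end data and regular systems. Let $P^{(2)}$ be the operad with two copies $c^0,c^1$ of each color $c$ of $P$, whose operations are those of $P$ between the underlying colors. The trees involving only one of the two copies form a closed set, on which the two choices define a regular system. Propositions~\ref{pr:filling} and~\ref{pr:master} hold for $P^{(2)}$ with the same proofs, and yield a $P^{(2)}$-algebra. Its restrictions to the two copies of $P$ are isomorphic through the identity operations $c^0\to c^1$. By Proposition~\ref{pr:rect} they are quasi-isomorphic to the algebras given by the two choices. The two functors are thus equivalent. \qed

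\section{The $(\infty,2)$-category $\Symp$}

\begin{definition}
We set $\Symp=\BB_{\CF}$, in the notation of Proposition~\ref{pr:lin}.
\end{definition}

Its objects are the signed sets, and they are fully dualizable by Proposition~\ref{pr:bord}. Points (ii) and (iii) of Theorem~\ref{th:B} follow from Propositions~\ref{pr:bord} and~\ref{pr:lin}, once the empty set is identified with the point. It remains to identify the tensor product and the Fukaya categories.

\subsection{The tensor product is the cartesian product}\label{ss:product}
Consider the following \emph{moves} on foams.
\begin{enumerate}[label=(M\arabic*)]
\item Replace a patch $S_0$ labeled by $M_A$ with the parallel patches $A\times S_0$. The adjacent seams keep their branes, and a seam left with no sheet is deleted.
\item Replace a seam labeled by $(A\sqcup A',L\times L')$ with two seams labeled by $(A,L)$ and $(A',L')$.
\item Erase a seam with two sheets labeled by a diagonal $\Delta_M$, and glue the two sheets.
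\item Reverse the orientation of a seam, and replace its label $(A,L)$ with $(-A,L)$.
\end{enumerate}
The same moves apply to the vertices of a graph and to its edges not meeting the boundary.

\begin{lemma}\label{l:moves}
Two graphs related by a move are equivalent as $1$-morphisms of $\Symp$.
\end{lemma}

\begin{proof}
A folding of a closed graph induces a folding of the graph obtained by a move, with the same triple $(M_\Gamma,\mathbf L_0,\mathbf L_1)$. We use the same Floer datum for both, which identifies their complexes. We claim that a move on a foam then preserves the induced map in cohomology.

By Lemma~\ref{l:coh} it is enough to find one regular decoration valid for both foams. Take a metric which is a product near all the seams. For (M1), take on $S_0$, outside the zones, a perturbation datum which is split with respect to the factors of $M_A$. For (M3), take a datum which is smooth across the erased seam; a solution is then smooth across it by elliptic regularity. For (M2) and (M4) nothing more is required. In each case the two foams have the same solutions and the same linearized operators. Regularity is achieved by sheetwise Hamiltonian perturbations on the new foam, supported away from the old seams (Step 4 of subsection~\ref{ss:filling}). These preserve the above requirements, which proves the claim.

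Let now $a'$ be obtained from a graph $a$ by a move, and let $x,y,z\in\{a,a'\}$. Perform the move on every copy of $a$. This turns $\bar x\cup y$ into $\bar a'\cup a'$. It turns the composition foam of $(x,y,z)$ into that of $(a',a',a')$, and the identity foam of $x$ into that of $a'$. The cohomological category spanned by $a$ and $a'$ is therefore isomorphic to the one spanned by two copies of $a'$, in which the two objects are isomorphic.
\end{proof}

For a signed set $A$, let $\delta_A:A\to M_A$ be the graph with one vertex, labeled by the diagonal of $M_A$, and one edge for each boundary point. Applying (M1) to the middle edge of $\bar\delta_A\circ\delta_A$, and then (M2) and (M3), gives $\id_A$. On the other hand, consider an interval labeled by $M_A$ and carrying two diagonal vertices. It becomes $\id_{M_A}$ by (M3), and it becomes $\delta_A\circ\bar\delta_A$ by (M1) applied to the middle edge, up to (M4). By Lemma~\ref{l:moves}, $\delta_A$ is an equivalence in $\Symp$.

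Taking for $A$ the empty set, a negative point and a pair of positive points gives Theorem~\ref{th:B}(i). We also obtain an equivalence
\begin{equation}\label{eq:fold}
\Symp(M,N)\simeq\Symp(\emptyset,M^-\times N).
\end{equation}
For a brane $L$ in a target $W$, let $a_L:\emptyset\to W$ be the graph with one edge and one vertex labeled by $L$. The same moves show that \eqref{eq:fold} sends the bivalent vertex labeled by $L\subset M^-\times N$ to $a_L$.

\subsection{Comparison with the Fukaya category}
By \eqref{eq:fold}, the next proposition completes the proof of Theorem~\ref{th:B}. We denote by $\Fuk(M)$ the ungraded $A_\infty$-category over $\F$ of the branes of $M$, constructed as in \cite[\S9]{Sei} and \cite[\S2]{She}. Up to quasi-isomorphism it does not depend on the consistent choice of regular perturbation data.

\begin{proposition}
The full subcategory of $\Symp(\emptyset,M)$ spanned by the graphs $a_L$ is equivalent to $\Fuk(M)$.
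\end{proposition}

\begin{proof}
The closed graph $[a_L,a_{L'}]$ is an interval. We fold it as a single segment, so that its end datum is a Floer datum in $M$. Of the two conventions for orienting squares, we use the one for which the boundary conditions appear in the order $(L,L')$.

Call \emph{polygon} a foam whose only patch is a disk, whose ends are such intervals, and which has exactly one outgoing end. The groups $\Diff_\partial$ and $\Homeo_\partial$ of a polygon are contractible. Up to homeomorphism, polygons are the operations of the colored operad $\cA$ whose algebras are the dg-categories with the branes of $M$ as objects. Define systems for $\cA$ as before, but without markings. Propositions~\ref{pr:filling} and~\ref{pr:master} still hold: markings only serve to trivialize bundles of foams, and bundles of polygons are trivial.

\emph{Step 1: a system for $\cA$ which computes $\Fuk(M)$.} Fix branes $L_0,\dots,L_d$ with $d\geq2$. Call a tree \emph{stable} if its vertices have arity at least $2$. The compactified cubes of the stable trees with $d$ inputs form the cubical decomposition of the associahedron $K_d$. Let $\mathcal R_d$ be the moduli space of disks with $d+1$ boundary punctures.

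By induction on $d$, choose on $\mathcal R_d$ strip-like ends, conformal metrics and perturbation data which are given by gluing near the boundary of the compactification $\overline{\mathcal R}_d$. Choose also smooth maps $\rho_T:Q_T\to\mathcal R_d$ for the stable trees, equal to $\rho_{T/e}$ for small $\ell_e$ and given by gluing for large $\ell_e$. These exist because $\mathcal R_d$ is contractible. Apply Step 4 of subsection~\ref{ss:filling} with perturbations supported over a large compact subset of $\mathcal R_d$. Since the universal linearized operator is onto without using the base directions, a generic perturbation makes the family over $\mathcal R_d$ and its finitely many pullbacks by the $\rho_T$ simultaneously regular. The pullbacks form a regular system on the stable trees, and we extend it to all the trees of $\cA$.

The $\rho_T$ assemble into a map $K_d\to\overline{\mathcal R}_d$. It sends each facet to the corresponding facet by a product of such maps, so it has degree $1$ modulo $2$ by induction. Consider a rigid solution over a point of $\mathcal R_d$. By regularity this point is not in the image of the cubes of non-binary trees, and it is a regular value on the other cubes. Hence the operations of $\Fuk(M)$ are
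\[ m_d=\sum_{T\text{ binary}}\mu_T. \]

Let $R_\cA$ be the dg-category given by Proposition~\ref{pr:rect}. With the notation of its proof, set $F_1=\iota$ and $F_d(x)=\sum_{T\text{ binary}}(T^+;x)$. We compute the differential of $F_d$. The contractions of the edges of $T$ cancel in pairs, since a tree with one ternary vertex has two binary resolutions. The cuts of the edges of $T^+$ give the terms $F_{d-j+1}(\dots,m_j(\dots),\dots)$ with $j\geq2$. The contraction of the new edge gives $\sum_T(T;x)$, which is the sum of the products $F_i\cdot F_{d-i}$. Thus $F:\Fuk(M)\to R_\cA$ is an $A_\infty$-functor, and it is a quasi-isomorphism.

\emph{Step 2: the restriction of $\CF$ to polygons.} Let $P'\subset P$ be the suboperad whose graphs are the intervals above, and whose cospans have as fibers polygons or thin intervals. There is an evident map $f:P'\to\cA$. Pull back the system of Step 1 along $f$. Markings satisfying (S0) and (S$\infty$) can be chosen by induction on the number of edges, since the homeomorphism groups of polygons are contractible. Extend the result to a regular system for $P$. By Theorem~\ref{th:A} we may use it to compute $\CF$.

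Proposition~\ref{pr:rect}, applied to $P'\to P$ and to $f$, shows that the restriction of $R(C)$ to $P'$ is quasi-isomorphic to $f^*R_\cA$. The proof of Proposition~\ref{pr:descent} restricts to polygons, and the analogue of \eqref{eq:ff} is fully faithful for the same reason. Let $\cF'\subset\cF$ be the subcategory of disjoint unions of intervals and polygons. It follows that $\CF|_{\cF'}$ is the composite
\[ \cF'\longrightarrow\mathrm{Env}(\cA)\xrightarrow{\ R_\cA\ }\cD, \]
where $\mathrm{Env}(\cA)$ is the symmetric monoidal envelope, an ordinary category, and the first functor records homeomorphism types.

The $\cF$-enriched category spanned by the $a_L$ is a symmetric monoidal functor $\mathrm{Env}(\cA)\to\cF$. Its identity and composition foams are polygons. It therefore factors through $\cF'$ and is a section of $\cF'\to\mathrm{Env}(\cA)$. Its image under $\CF$ is thus $R_\cA$, and we conclude by Proposition~\ref{pr:lin}(iii).
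\end{proof}

For linear graphs $a$ and $b$, the graph $\bar a\cup b$ is a cyclic generalized correspondence, and the composition foams are quilted pairs of pants. In cohomology one thus recovers the quilted Floer groups and products of \cite{WW1}.

\subsection{Proof of Theorem~\ref{th:C}}
Let $Z_M$ be the composite $\Bord\to\BB\to\Symp$, where the first functor labels everything by $M$. On closed $1$-manifolds and the surfaces between them it is $\CF$. Fold the circle into two segments, and take the Floer datum induced by a regular Hamiltonian Floer datum on $M$. Its complex is then the Hamiltonian Floer complex. Surfaces can be given sheetwise decorations, whose counts are the operations of \cite{PSS}. By \cite{PSS}, the pair of pants gives the quantum product, with the Novikov variable set to $1$. For a closed surface the count is the Gromov--Witten invariant with fixed domain, summed over all homology classes. \qed

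\subsection{Proof of Theorem~\ref{th:D}}
The functor $\Phi=\Symp(\emptyset,-):\Symp\to\PrL$ is lax symmetric monoidal, and $\Phi(\emptyset)=\cD$. Its structure maps
\begin{equation}\label{eq:kunneth}
\Phi(A)\otimes\Phi(B)\longrightarrow\Phi(A\sqcup B)
\end{equation}
preserve colimits and send the compact generators $a\otimes b$ to the compact objects $a\sqcup b$. They are fully faithful on these generators because $\CF$ is monoidal. Hence they are fully faithful.

By Theorem~\ref{th:B}(iv) and Lemma~\ref{l:moves}, the hypothesis says that $\id_M$ is split-generated by composites $a_{L'}\circ\bar a_L$. Any graph $c:\emptyset\to M\sqcup B$ is then split-generated by the graphs
\[ \big((a_{L'}\circ\bar a_L)\sqcup\id_B\big)\circ c\ \simeq\ a_{L'}\sqcup\big((\bar a_L\sqcup\id_B)\circ c\big). \]
So \eqref{eq:kunneth} is an equivalence for $A=M$. The identity of the dual of $M$ is also split-generated by graphs factoring through $\emptyset$, so the same holds for the negative point. Therefore $\Phi\circ Z_M$ is symmetric monoidal, and it restricts to $\CF$ on the endomorphisms of the unit.

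The case $B=\emptyset$ shows that the $a_L$ compactly generate $\Phi(M)$, which is thus the derived category of modules over $\Fuk(M)$. Finally, the value on the circle is the trace of the identity of $\Phi(M)$, that is, the Hochschild complex of $\Fuk(M)$ over $\Lambda$. \qed

\section{Compactness, transversality and gluing}\label{s:analysis}

\subsection{Recollections}
Near a point of a seam labeled by $(A,L)$, the product metrics identify all the sheets with one half-disk. The equation becomes the inhomogeneous Cauchy--Riemann equation for a map to $M_A$ with boundary on $L$. In a zone, and in particular on the ends and necks, it is the equation for a strip in $M_\Gamma$. These descriptions agree on overlaps, and folding preserves the spaces $W^{1,p}$. The following standard results only depend on these local forms; see \cite[\S\S8--9]{Sei} and \cite{WW2,Mau,MWW}.
\begin{enumerate}[label=(A\arabic*)]
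\item The linearized operators are Fredholm. Their index is additive under gluing and changes by the Maslov index when the homotopy class of the map changes. Their adjoints satisfy unique continuation.
\item A sequence of solutions of bounded energy, on domains which converge or stretch along necks, has a subsequence converging away from finitely many points to solutions on the limiting pieces and to Floer trajectories. At each of these points, at least the energy of a nonconstant pseudo-holomorphic sphere or disk is lost.
\item Consider two regular solutions of virtual dimension $0$, or one such solution and a trajectory of index $1$, with the same limit at a common end. The solutions close to this broken configuration, the neck length being a parameter in the first case, are regular and form a single end of a $1$-manifold.
\end{enumerate}

\subsection{Compactness}

\begin{lemma}\label{l:energy}
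For maps on the fibers of $X_T$ which satisfy the seam conditions and have given limits, the topological energy minus $\tau\ind u$ is constant.
\end{lemma}

\begin{proof}
The base is connected, so we may compare two maps $u,u'$ on the same foam. Gluing $u$ to $u'$ with reversed orientation gives a map from a foam without ends. Its area is the difference of the topological energies, and its Maslov index is the difference of the indices. Each seam is now a loop in some $L\subset M_A$, and it bounds a disk in $M_A$ since targets are simply connected. The components of these disks cap off the patches into closed surfaces. We have $\omega=2\tau c_1$ on the closed surfaces and $\omega=\tau\mu$ on the disks. By additivity, the area is $\tau$ times the Maslov index.
\end{proof}

The geometric and topological energies differ by the integral of the curvature of $K$. This curvature vanishes on the ends and necks. By (S$\infty$) and induction on the number of edges, its integral is bounded uniformly over $Q_T$. A bound on the index thus gives a bound on the energy.

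Consider a sequence of solutions for $X_T$ of virtual dimension $v\leq1$, and pass to a limit by (A2). Suppose that $m$ lengths tend to infinity, that $r$ nonconstant trajectories break off, and that bubbling occurs at $b$ points. Let $u_0,\dots,u_m$ be the limiting solutions for the trees obtained by cutting the $m$ long edges. A bubble has positive area and even Maslov index, so its energy is at least $2\tau$. A nonconstant trajectory has index at least $1$. Lemma~\ref{l:energy} therefore gives
\begin{equation}\label{eq:dim}
v\ \geq\ \sum_{i=0}^m\vdim u_i+m+r+2b.
\end{equation}
If the families carrying the $u_i$ are regular, then $\vdim u_i\geq0$. In that case $b=0$ and $m+r\leq v$.

\subsection{Proof of Proposition~\ref{pr:master}}
By \eqref{eq:dim} the moduli spaces of dimension $0$ are compact, hence finite. In a moduli space of dimension $1$, a divergent sequence has $m+r=1$, and all its limiting pieces are rigid. By (A3) the ends of the moduli space correspond bijectively to these broken configurations. Those with $r=1$ contribute $[\partial,\mu_T]$, and those with $m=1$ contribute the terms $\mu_{T'_e}\circ_e\mu_{T''_e}$.

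Where $\ell_e$ is small, (S0) shows that the moduli space is the product of an interval and of the rigid solutions for $T/e$. The latter avoid the other faces, since solutions of negative virtual dimension do not exist. The boundary over $\ell_e=0$ hence contributes $\mu_{T/e}$. The total number of ends and boundary points is even, which is \eqref{eq:master}. \qed

\subsection{Proof of Proposition~\ref{pr:filling}}\label{ss:filling}
We proceed by induction on the number of edges. Let $T$ be a tree outside the given closed set, and suppose that all the trees with fewer edges have been treated.

\emph{Step 1: near the boundary.} Choose $\varepsilon$ smaller, and $R$ larger, than the constants of the finitely many trees obtained from $T$ by contractions and cuts. Conditions (S0) and (S$\infty$) prescribe $(X_T,\phi_T)$ on the open sets $\{\ell_e<\varepsilon\}$ and $\{\ell_e>R\}$. Two prescriptions agree on their overlap, because the smaller trees satisfy the same conditions and gluing is associative. This defines $(X_T,\phi_T)$ on $N=Q_T\setminus[\varepsilon,R]^{E(T)}$. In the next steps we only modify it over a compact subset of $(0,\infty)^{E(T)}$, so (S0) and (S$\infty$) persist with new constants.

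\emph{Step 2: the marked bundle.} The space $Q_T\times\Delta^k$ is contractible. We can therefore trivialize $\Sigma_T$ relative to its ends, with fiber a smooth foam $X_0$. The marking then becomes a family, indexed by $\Delta^k$, of topological trivializations of the smooth bundle $X_T|_N$. By Lemma~\ref{l:smooth} and the contractibility of $\Delta^k$, this family is homotopic to a single smooth trivialization. We use the latter to extend $X_T$ as a trivial bundle over $Q_T$. We extend $\phi_T$ by running the homotopy along a cutoff function on $N$.

\emph{Step 3: the decoration.} An admissible metric is obtained by choosing a metric on the seams, then germs of collars, then an extension to the patches. Each choice ranges over a contractible space, so the family of metrics extends over $Q_T$.

For a given metric, the Hamiltonian terms form an affine space. The compatible almost complex structures form a convex set under the Cayley transform centered at a fixed structure on each factor, and this identification respects products. Choose a family $D^0$ of perturbation data over $Q_T$ which is sheetwise outside thin collars of the ends. Over $N$, take these collars inside the zones of the given family $D$. Let $\chi$ be a cutoff function supported in $N$ and equal to $1$ outside a compact subset of $(0,\infty)^{E(T)}$. Then $\chi D+(1-\chi)D^0$ is a family of perturbation data over $Q_T$. Over $N$ it has the same zones as $D$.

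\emph{Step 4: regularity.} Where some $\ell_e$ is small, the family is regular because $X_{T/e}$ is. It is also regular where some $\ell_e$ is large enough. Otherwise, there would be non-regular solutions of virtual dimension at most $1$ converging to a limit with $m\geq1$. All the pieces of the limit belong to smaller trees. By \eqref{eq:dim} it consists of two rigid regular solutions, which contradicts (A3).

The family is thus regular outside an open box $\Omega$ with compact closure in $(0,\infty)^{E(T)}$. We add to $K$ sheetwise Hamiltonian terms supported over $\overline\Omega$, away from the seams and from thin collars of the ends, taken in a Banach space of smooth perturbations as in \cite[\S9]{Sei}. Hamiltonian vector fields span the tangent space of each factor. For a solution over a point of $\Omega$, an element of the cokernel orthogonal to all these perturbations therefore vanishes outside the collars. It then vanishes on the ends by unique continuation. So the universal linearized operator is onto, even without the directions of the base. By the Sard--Smale theorem a generic perturbation makes the family regular over $\Omega$, and it is unchanged elsewhere. \qed

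\subsection{Proof of Lemma~\ref{l:coh}}
The first assertion is the proof of Proposition~\ref{pr:master} for a family over a point. Two regular decorated foams that are homeomorphic relative to their ends are joined by a regular family over an interval, by Steps 2--4. Its count is a chain homotopy. Joining a glued foam to long necks by a regular family over $[0,\infty)$ gives, as for a tree with one edge, the compatibility with gluing. On a product cylinder with translation invariant data the only rigid solutions are constant, so the count is the identity.

For the last assertion, choose a decoration which is sheetwise outside collars of a common width. The incoming ends can then be regarded as a single end with the product datum, whose complex is the tensor product of their complexes. The reversed cylinder gives an inverse in cohomology by the previous assertions. \qed

\section{Towards the general case}\label{s:towards}

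Our results have the following limits. We work over $\F$ and without gradings. Over other rings, or with gradings, the theory is expected to be twisted by a determinant line on the moduli spaces of surfaces, as in \cite{Cos}, and the bordism category would have to be modified accordingly. The operations are indexed by the moduli spaces of smooth surfaces and not by their Deligne--Mumford compactifications. We have not compared, at the chain level, the functors induced by correspondences with those of \cite{MWW}. Nor have we shown that a general graph is represented by an immersed Lagrangian with a bounding cochain, as \cite{Fuk,AB} suggest.

The arguments of parts~\ref{p:top} and~\ref{p:alg} make no use of the geometry of the labels. The main question left open is therefore an analytic one.

\paragraph{\textbf{Problem.}} Can virtual counts of pseudo-holomorphic foams, for arbitrary closed symplectic manifolds and unobstructed Lagrangians, be arranged into a tree algebra over a suitably twisted version of the operad $P$?

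\end{document}
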